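% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\NoBlackBoxes
\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\g{\gamma}
\def\k{\kappa}
\def\l{\lambda}
\def\s{\sigma}
\def\v{\varphi}
\def\R{\Bbb R}
\def\N{\Bbb N}
\def\Z{\Bbb Z}
\def\T{\Bbb T}
\topmatter
\title
Spectra of winding cocycles
\endtitle
\abstract We study absolutely continuous circle cocycles of non-zero degree over an irrational rotation. For every rotation and every non-zero degree, the generic such cocycle defines an Anzai skew product with simple singular spectrum. This settles a question left open by the work of Iwanik, Lema\'nczyk and Rudolph. On the other hand, if the derivative of the cocycle is in $L\log L$, in particular if the cocycle is $C^1$, then its weighted operator has Lebesgue spectrum, with multiplicity equal to the modulus of the degree. Both proofs treat cocycles as infinite sums of coboundaries.
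\endabstract
\endtopmatter
\document

\heading \S0 Introduction\endheading

Let $\T=\R/\Z$, equipped with Lebesgue measure, and let $Tx=x+\a$ be an irrational rotation. Write $e(x)=e^{2\pi ix}$ and $e_m(x)=e(mx)$.

A measurable function $\v:\T\to\T$ (a {\it cocycle}) defines the {\it Anzai skew product}
$$T_\v(x,y)=(x+\a,y+\v(x))$$
on $\T^2$, and the {\it weighted operator}
$$V_\v\psi=e(\v)\cdot\psi\circ T$$
on $L^2(\T)$. The Koopman operator of $T_\v$ is unitarily equivalent to $\bigoplus_{l\in\Z}V_{l\v}$. We have $V_\v^n\psi=e(\v^{(n)})\cdot\psi\circ T^n$, where $\v^{(0)}=0$ and $\v^{(n+1)}=\v^{(n)}+\v\circ T^n$ for $n\in\Z$.

A {\it coboundary} is a function $g\circ T-g$ with $g$ measurable, and $g$ is its {\it transfer function}. Cocycles which differ by a coboundary are {\it cohomologous}. Their weighted operators are conjugate by multiplication by $e(g)$.

\subheading{Cocycles of non-zero degree}
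A continuous cocycle has the form $\v(x)=dx+f(x)$ with $f:\T\to\R$ continuous. The integer $d$ is its {\it degree}. We assume throughout that $d\ne0$.

If $f$ is constant, then $V_\v$ maps $e_m$ to a multiple of $e_{m+d}$, and so has Lebesgue spectrum of multiplicity $|d|$ (\cite{An}). The study of perturbations of this example was begun by Kushnirenko \cite{Ku}.

Iwanik, Lema\'nczyk and Rudolph \cite{I-L-R} proved that the spectrum is Lebesgue when $f$ is absolutely continuous and $f'$ has bounded variation. Dini type conditions on $f'$ also suffice (\cite{Iw}, \cite{Ti}). In the other direction, \cite{I-L-R} contains a continuous coboundary of bounded variation and degree one, and singular spectrum occurs for cocycles with jumps (\cite{I-L-M}).

For general absolutely continuous $f$, it is shown in \cite{I-L-R} that $V_\v^n\to0$ weakly. This leaves the question:

\smallskip
{\sl Can an absolutely continuous cocycle of non-zero degree have singular spectrum?}
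\smallskip

\noindent It is recorded as open in the survey of Kanigowski and Lema\'nczyk \cite{K-L}, in the section on weighted operators.

That section also discusses Kushnirenko's problem of finding the multiplicity of $V_\v$. Guenais \cite{Gu} obtained upper bounds, which for absolutely continuous cocycles give multiplicity at most $|d|$. For sufficiently smooth cocycles, a matching lower bound can be deduced from the index theorem of \cite{A-B-J}. Neither result is used below.

\subheading{The main results}
Let $\omega:(0,1]\to(0,\infty)$ be non-decreasing, with $\omega(t)/t\to\infty$ as $t\to0$. Let $AC_\omega$ be the Banach space obtained by closing the real trigonometric polynomials in the norm
$$\|f\|_\omega=\|f\|_\infty+\|f'\|_1+\sup_{x\in\T,\ 0<t\le1}\frac{|f(x+t)-f(x)|}{\omega(t)}.$$
For $\omega\equiv1$ this is the space of all real absolutely continuous functions on $\T$, with its usual topology.

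\proclaim{Theorem 1}
Let $\a$ be irrational and $d\ne0$. There is a dense $G_\d$ set of $f\in AC_\omega$ such that, for $\v(x)=dx+f(x)$, the operators $V_{l\v}\ (l\in\Z)$ have simple, singular and mutually singular spectra.

In particular, $T_\v$ has simple singular spectrum.
\endproclaim

\proclaim{Theorem 2}
Let $\a$ be irrational and $d\ne0$. Let $\v(x)=dx+f(x)$, where $f$ is absolutely continuous and
$$\int_\T|f'|\log^+|f'|<\infty.$$
Then $V_\v$ has Lebesgue spectrum of multiplicity exactly $|d|$.

In particular, $T_\v$ has countable Lebesgue spectrum on the orthocomplement of the functions of $x$.
\endproclaim

\remark{Remarks}
\par 1) The two theorems locate the threshold in two scales of regularity. The spectrum is always Lebesgue if $f'\in L^p$ for some $p>1$, and it is generically singular for $p=1$. It is always Lebesgue if $f$ is Lipschitz, and every weaker modulus of continuity $\omega$ allows singular examples.
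\par 2) By \cite{I-L-R}, the skew products of theorem 1 are mixing on the orthocomplement of the functions of $x$.
\par 3) If $\a$ has bounded partial quotients and $f'\in L^2$, then $f$ is cohomologous to a constant, by Fourier series. For general $\a$, we know of no earlier result covering all $C^1$ cocycles.
\endremark

\subheading{Sums of coboundaries}
Our method comes from Aaronson, Lema\'nczyk and Voln\'y \cite{A-L-V}. They build a cocycle as a series of coboundaries. Each term secures one finite condition, and the later terms are taken so small that the condition survives. Their conditions produce essential values. We replace these by conditions on polynomials in the weighted operators (\S1).

The terms of our series (\S2) are primitives of Riesz products. A Riesz product has $L^1$ norm one, however many resonant frequencies it carries. So a perturbation which is small in $AC_\omega$ can create a small correlation at very many times, and a law of large numbers converts these correlations into singularity. This use of Riesz products is classical in the theory of lacunary series (\cite{Zy}). For non-trivial absolutely continuous cocycles of degree zero over rotations of bounded type, see \cite{L-V}.

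For theorem 2 we run the method backwards. The given cocycle is split into a series of coboundaries, and their transfer functions are altered on sets of summable measure (\S5). As in \cite{A-L-V}, the Borel--Cantelli lemma shows that the cohomology class is unchanged. The new series has absolutely continuous spectrum by an entropy estimate (\S\S3, 4). That estimate is in the spirit of the Hellinger criterion of \cite{K-L-S}, and of the use of entropy in \cite{D-K}.

\subheading{Notation}
For $x\in\R$, $\|x\|$ is the distance from $x$ to $\Z$. Let $p_k/q_k$ be the convergents of $\a$, indexed so that $1=q_1<q_2<\cdots$, and set $\d_k=\a-p_k/q_k$. Recall that
$$\frac1{2q_kq_{k+1}}<|\d_k|<\frac1{q_kq_{k+1}},\qquad
\|m\a\|>\frac1{2q_{k+1}}\quad(0<|m|<q_{k+1}),\tag0.1$$
and that $q_k^2|\d_k|<\frac12$ for infinitely many $k$. Since $q_{k+2}\ge2q_k$,
$$\sum_{l\le k}q_l\le4q_k,\qquad\sum_{l\ge k}\frac1{q_l}\le\frac4{q_k}.\tag0.2$$
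The spectral measure of a vector $\psi$ under a unitary operator $V$ is the measure $\s$ on $\T$ with $\int e(nt)\,d\s(t)=\langle V^n\psi,\psi\rangle$.

We end the introduction with a case of Helson's purity law \cite{He}.

\proclaim{Uniformity lemma}
If $V_\v$ has absolutely continuous spectrum, then it has Lebesgue spectrum of constant multiplicity.
\endproclaim
\demo{Proof}
Give the multiplicity function the value $0$ where the density of the maximal spectral type vanishes. It is then defined Lebesgue a.e. Multiplication by $e_1$ conjugates $V_\v$ to $e(\a)V_\v$, so this function is invariant under rotation by $\a$. Hence it is constant.
\hfill\qed\enddemo

\heading \S1 Finite spectral conditions\endheading

Fix $\a$ and $d$. For $f\in AC_\omega$ and $l\in\Z$, write $V_{l,f}=V_{l(dx+f)}$.

\subheading{\it Definition}
Let $l\ne l'$ and $j\ge1$. We say that $f$ satisfies $\text{Sep}(l,l',j)$ if there is a polynomial $Q$ with $\int_\T|Q(e(t))|^2dt<1/j$ such that
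$$\|Q(V_{l,f})e_m-e_m\|_2<\frac1j,\qquad\|Q(V_{l',f})e_m\|_2<\frac1j\qquad(|m|\le j).$$

\subheading{\it Definition}
Let $ld>0$ and $j\ge1$. We say that $f$ satisfies $\text{Cyc}(l,j)$ if there are $\psi\in L^2(\T)$ and Laurent polynomials $Q_m$ such that
$$\|Q_m(V_{l,f})\psi-e_m\|_2<\frac1j\qquad(|m|\le j).$$

The map $f\mapsto V_{l,f}$ is continuous from the uniform norm to the operator norm. So each of these conditions defines an open subset of $AC_\omega$.

\proclaim{Proposition 1.1}
If $f$ satisfies all the conditions $\text{\rm Sep}(l,l',j)$ and $\text{\rm Cyc}(l,j)$, then the operators $V_{l,f}\ (l\in\Z)$ have simple, singular and mutually singular spectra.
\endproclaim
\demo{Proof}
Let $\s_{l,m}$ be the spectral measure of $e_m$ under $V_{l,f}$. Fix $l\ne l'$ and $m,m'$. The polynomials given by $\text{Sep}(l,l',j)$ tend, as $j\to\infty$, to $1$ in $L^2(\s_{l,m})$ and to $0$ in $L^2(\s_{l',m'}+\text{Leb})$. A subsequence converges a.e. for both measures, so $\s_{l,m}\perp\s_{l',m'}+\text{Leb}$. Since the $e_m$ span $L^2(\T)$, the singularity statements follow.

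If $ld>0$, the conditions $\text{Cyc}(l,j)$ give cyclic subspaces $Z_j$ of $V_{l,f}$ such that $\text{dist}(\psi,Z_j)\to0$ for every $\psi\in L^2(\T)$. This is a standard criterion for simple spectrum (see \cite{Da, lemma 2.3}). Complex conjugation carries $V_{l,f}$ to $V_{-l,f}$, and $V_{0,f}$ is the Koopman operator of $T$. So these have simple spectrum too.
\hfill\qed\enddemo

\heading \S2 Proof of theorem 1\endheading

The inductive step is lemma 2.2. The coboundaries it needs are supplied by the following lemma.

\proclaim{Lemma 2.1}
Let $c\in\R$, $b\in\N$ and $\e>0$. There are integers $0\le r,s<b$ with $\gcd(r,s,b)=1$, pairwise distinct non-zero numbers $\l_l$ (indexed by the $l\in\Z$ with $b\mid ld$), real trigonometric polynomials $f_K$ of zero mean, and polynomials $P_K\ (K\ge1)$, such that:
\roster
\item $\|f_K\|_\omega<\e$, and $\|f_K\|_\infty\to0$;
\item $|P_K|\le1$ on the unit circle, and $\int_\T|P_K(e(\theta))|^2d\theta\to0$;
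\item if $b\mid ld$, then $P_K(V_{l,c+f_K})\to\l_lW_l$ strongly, where
$$W_l\psi(x)=e\Bigl(\frac{ld}b\,rx\Bigr)\psi(x+t),\qquad t=\frac{s+r\a}b.$$
\endroster
\endproclaim
\demo{Proof}
{\it The constants.} Set $c_n=nc+d\a n(n-1)/2$, so that $(dx+c)^{(n)}=dnx+c_n$. By compactness there is an infinite set $\Cal Q$ of convergents $p/m$ of $\a$ along which
$$m\equiv-r,\quad p\equiv s\pmod b,\qquad m(m\a-p)\to\b\in[-\tfrac12,\tfrac12],$$
and along which, with $n=(m+r)/b$, the numbers $c_n$ converge modulo $1$ to some $c_*\in\R$. Since $\gcd(m,p)=1$, we have $\gcd(r,s,b)=1$. Also,
$$n\a-t=\frac{p-s}b+\frac{m\a-p}b\to0\pmod1.\tag2.1$$

The number $z=\int_0^{1/b}e(\b y)\,dy$ is non-zero, because $|\b|/b<1$. Write $z=|z|e(\phi)$. Let $J_\nu$ denote the Bessel functions, defined by $e^{iu\sin2\pi y}=\sum_\nu J_\nu(u)e(\nu y)$. They are real on $\R$, and each has only countably many zeros. Choose $0<\eta<\e/3$ so that $J_{-ld/b}(l\eta|z|)\ne0$ whenever $b\mid ld$. Choose $\vartheta\in\R$ so that $\zeta=c_*-\frac db(\vartheta+\phi)$ is irrational. Set
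$$\Xi(y)=\frac{\eta|z|}{2\pi}\sin2\pi(y+\vartheta+\phi),\qquad
\Theta_l(y)=e\Bigl(lc_*+\frac{ld}by+l\,\Xi(y)\Bigr),$$
and
$$\l_l=\int_\T\Theta_l=e(l\zeta)J_{-ld/b}(l\eta|z|).$$
These numbers are non-zero. They are distinct, since $e((l-l')\zeta)$ is not real for $l\ne l'$.

\smallskip
{\it The coboundary.} Fix $K$. We choose denominators $m_1<\dots<m_K$ from $\Cal Q$, one after another. Every requirement below holds once each $m_k$ is large enough in terms of $K$ and $m_1,\dots,m_{k-1}$. The first is that $m_k>2(m_1+\dots+m_{k-1})$. Set $n_k=(m_k+r)/b$, $R_0=1$, and
$$R_k(x)=\prod_{j=1}^k\bigl(1+\cos2\pi(m_jx+\vartheta)\bigr).$$
Then $R_k\ge0$ and $\int R_k=1$. Let $f=f_K$ be the primitive of $\eta(R_K-1)$ with zero mean, and let $P_K(w)=\frac1K\sum_{k=1}^Kw^{n_k}$. The $n_k$ are distinct, so (2) holds.

We have
$$\|f'\|_1\le2\eta,\qquad\|f'\|_\infty\le2^K\eta,\qquad\|f\|_\infty\le2^K\eta/m_1.$$
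Thus $|f(x+y)-f(x)|\le2^K\eta\min(y,2/m_1)$ for $y>0$. Since $y/\omega(y)\to0$ as $y\to0$, taking $m_1$ large gives $\|f\|_\infty\le1/K$ and $\|f\|_\omega\le3\eta$. This is (1).

\smallskip
{\it Its ergodic sums.} We claim that the $m_k$ can be chosen so that
$$\sup_x|f^{(n_k)}(x)-\Xi(m_kx)|\le\frac4K\qquad(1\le k\le K).\tag2.2$$
Write $f=\sum_{j=1}^K(F_j+H_j)$, where $H_j$ has zero mean and
$$F_j(x)=\frac{\eta\sin2\pi(m_jx+\vartheta)}{2\pi m_j},\qquad
H_j'(x)=\eta(R_{j-1}(x)-1)\cos2\pi(m_jx+\vartheta).$$

The frequencies of $H_j$ are $\pm m_j+\nu$, where $\nu$ runs over a finite set of non-zero integers determined by $m_1,\dots,m_{j-1}$. As $m_j\to\infty$, the Fourier coefficients of $H_j$ tend to $0$, while $\|(\pm m_j+\nu)\a\|\to\|\nu\a\|>0$. So we may require that $H_j$ has a transfer function bounded by $K^{-2}$. Then $|\sum_jH_j^{(n)}|\le2/K$ for every $n$.

For $j>k$ we have $|F_j^{(n_k)}|\le\eta n_k/m_j$, which is at most $K^{-2}$ when $m_j$ is large.

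For $j<k$, summing the geometric series gives
$$|F_j^{(n_k)}|\le\frac\eta{4m_j}\cdot\frac{\|m_jn_k\a\|}{\|m_j\a\|}.$$
By (2.1), $\|m_jn_k\a\|\to\|m_jt\|$ as $m_k\to\infty$. If $p$ is the numerator belonging to $m_j$, then
$$m_jt=\frac{m_js+rp}b+\frac rb(m_j\a-p),$$
and the first term is an integer. Hence $\|m_jt\|\le\|m_j\a\|$. So we may require that $|F_j^{(n_k)}|\le\eta/m_j\le K^{-2}$.

Finally, if $p$ is the numerator belonging to $m_k$, then
$$F_k^{(n_k)}(x)=\frac\eta{2\pi}\,\text{Im}\Bigl[e(m_kx+\vartheta)\cdot\frac1{m_k}\sum_{\nu=0}^{n_k-1}e\Bigl(\frac\nu{m_k}\,m_k(m_k\a-p)\Bigr)\Bigr].$$
The Riemann sum tends to $z$ as $m_k\to\infty$. So we may require that $F_k^{(n_k)}$ is within $1/K$ of $\Xi(m_k\,\cdot)$. Adding these estimates gives (2.2).

\smallskip
{\it The average.} We also require that $\|n_k\a-t\|\le1/K$ and $\|c_{n_k}-c_*\|\le1/K$. By the Riemann--Lebesgue lemma, we may require further that the functions $\Theta_l(m_k\,\cdot)-\l_l\ (1\le k\le K)$ have pairwise inner products of modulus at most $1/K$, for each $|l|\le K$ with $b\mid ld$. For such $l$,
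$$\Bigl\|\frac1K\sum_{k=1}^K\Theta_l(m_k\,\cdot)-\l_l\Bigr\|_2^2\le\frac5K.\tag2.3$$
Let $\psi$ be a trigonometric polynomial. Then
$$V_{l,c+f}^{n_k}\psi(x)=e\Bigl(lc_{n_k}+\frac{ld}b(m_k+r)x+lf^{(n_k)}(x)\Bigr)\psi(x+n_k\a).$$
By (2.2), this differs from $\Theta_l(m_kx)W_l\psi(x)$ by $O_{l,\psi}(1/K)$, uniformly in $x$ and $k$. Averaging over $k$ and using (2.3) gives $P_K(V_{l,c+f_K})\psi\to\l_lW_l\psi$. These operators are contractions, so (3) follows.
\hfill\qed\enddemo

\proclaim{Lemma 2.2}
Let $f_0$ be a real trigonometric polynomial, let $\e>0$, and fix one of the conditions of \S1. There is a real trigonometric polynomial $f$ of zero mean, with $\|f\|_\omega<\e$, such that $f_0+f$ satisfies that condition.
\endproclaim
\demo{Proof}
Write $f_0=c+g\circ T-g$, with $g$ a real trigonometric polynomial. If $G_l$ denotes multiplication by $e(lg)$, then for every $f$
$$V_{l,f_0+f}=G_l^{-1}V_{l,c+f}G_l.\tag2.4$$

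For $\text{Sep}(l,l',j)$, apply lemma 2.1 with $b=1$. Then every $W_l$ is the identity. Set
$$Q_K=\frac{P_K\,(P_K-\l_{l'})}{\l_l\,(\l_l-\l_{l'})}.$$
By (2.4), $Q_K(V_{l,f_0+f_K})\to I$ and $Q_K(V_{l',f_0+f_K})\to0$ strongly. Also $\int|Q_K(e(\theta))|^2d\theta\to0$. So $f=f_K$ works for large $K$.

For $\text{Cyc}(l,j)$, apply lemma 2.1 with $b=ld$. Put $V=V_{l,c}$ and $V_K=V_{l,c+f_K}$. Then $V_K\to V$ in norm, and $\l_l^{-1}P_K(V_K)\to W_l$ strongly. The operators involved are normal and uniformly bounded, so their adjoints converge strongly too. It follows that each element of the $*$-algebra $\Cal A$ generated by $V$ and $W_l$ is a strong limit of Laurent polynomials in $V_K$. By (2.4), it is now enough to show that $\Cal A$ has a cyclic vector.

For $(\nu,y)\in\Z\times\T$, let $U(\nu,y)\psi=e_\nu\cdot\psi(\cdot+y)$. Up to scalars, $U$ is a homomorphism, $V=U(b,\a)$ and $W_l=U(r,t)$. Let $a=\gcd(r,b)$. The group generated by $(b,\a)$ and $(r,t)$ contains an element of the form $(a,y)$. It also contains
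$$\frac ba(r,t)-\frac ra(b,\a)=\Bigl(0,\frac sa\Bigr).$$
Since $\gcd(s,a)=1$, the algebra $\Cal A$ contains translation by $1/a$. Hence it contains the projection onto the closed span of $\{e_m:m\equiv\nu\bmod a\}$, for each $\nu$. The operators $U(a,y)^{\pm1}\in\Cal A$ map $e_m$ to non-zero multiples of $e_{m\pm a}$. Therefore $e_0+\dots+e_{a-1}$ is cyclic for $\Cal A$.
\hfill\qed\enddemo

\demo{Proof of theorem 1}
There are countably many conditions in \S1. Each defines an open subset of $AC_\omega$, which is dense by lemma 2.2. Their intersection is a dense $G_\d$ set, and proposition 1.1 applies to each of its points.
\hfill\qed\enddemo

\remark{Remark}
An individual example is a sum of coboundaries. Enumerate the conditions, and use lemma 2.2 to choose the $k$th term so that the $k$th partial sum satisfies the $k$th condition. Take each term so small that the whole sum stays in the open sets already reached. Every partial sum then gives Lebesgue spectrum of multiplicity $|d|$, while the sum gives simple singular spectrum.
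\endremark

\heading \S3 A criterion for absolute continuity\endheading

From now on, $N$ and $N'$ range over $\{1,2,4,8,\dots\}$, and $C$ denotes absolute constants.

Let $B$ be the $5$-fold convolution power of $1_{[0,1]}$. It is $C^3$, positive on $(0,5)$, and equal to $x^4/24$ on $[0,1]$ and to $(5-x)^4/24$ on $[4,5]$. Hence $\sqrt B$ has a Lipschitz derivative on $\R$. Set
$$\tau_N=\frac1{80N},\qquad\k_N(x)=\tau_N^{-1}B(x/\tau_N),$$
and regard $\k_N$ as a probability density on $\T$. For $N\ge2$,
$$\k_{N/2}=\k_N*\nu_N,\tag3.1$$
where $\nu_N$ gives mass $\pi_j=2^{-5}\binom5j$ to the point $j\tau_N\ (0\le j\le5)$.

\proclaim{Proposition 3.1}
Let $V$ be a unitary operator, let $\psi$ be a unit vector with spectral measure $\s$, and let $\sum_N\b_N^2<\infty$. Suppose that for every $N$ and every $|h|\le1/(16N)$ there is a unitary operator $L$ such that
$$\|e(-nh)LV^n\psi-V^n\psi\|\le\Bigl(1+\frac{|n|}N\Bigr)^2\b_N\qquad\forall\ n\in\Z.$$
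Then $\s$ has a density $p$, and for every $N$
$$\|p-\s*\k_N\|_1\le C\Bigl(\sum_{N'\ge N}\b_{N'}^2\Bigr)^{1/2}.$$
\endproclaim
\demo{Proof}
Put $p_N=\s*\k_N$, and expand $\sqrt{\k_N(x)}=\sum_na_ne(-nx)$. By the regularity of $\sqrt B$ and scaling,
$$\sum_n|a_n|^2\Bigl(1+\frac{|n|}N\Bigr)^4\le C.$$
Let $Y(\theta)=\sum_na_ne(-n\theta)V^n\psi$. By the spectral theorem, $\|Y(\theta)\|^2=p_N(\theta)$. Since $L$ is unitary,
$$\bigl|\sqrt{p_N(\theta+h)}-\sqrt{p_N(\theta)}\bigr|\le\|LY(\theta+h)-Y(\theta)\|.$$
Parseval's identity in $\theta$ now gives
$$\bigl\|\sqrt{p_N(\cdot+h)}-\sqrt{p_N}\bigr\|_2\le C\b_N\qquad(|h|\le5\tau_N).\tag3.2$$

For continuous probability densities write $H(u)=\int u\log u$ and $D(u|w)=\int u\log(u/w)$. If $\nu$ is a finitely supported probability, then
$$H(u)-H(u*\nu)=\int D\bigl(u(\cdot-h)\,\big|\,u*\nu\bigr)\,d\nu(h).\tag3.3$$

Let $y_0,\dots,y_5\ge0$, and suppose that $\bar y=\sum_j\pi_jy_j>0$. Using $\log x\le x-1$, and then $y_j\le32\bar y$, we get
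$$\align\sum_j\pi_jy_j\log\frac{y_j}{\bar y}&\le\sum_j\pi_j\frac{(y_j-\bar y)^2}{\bar y}\le\sum_j\pi_j\frac{(y_j-y_0)^2}{\bar y}\\
&\le128\sum_j\pi_j(\sqrt{y_j}-\sqrt{y_0})^2.\endalign$$
Take $y_j=p_N(\theta-j\tau_N)$ and integrate in $\theta$. By (3.1), (3.2) and (3.3),
$$H(p_N)-H(p_{N/2})\le C\b_N^2.$$

Fix $N'>N$, and let $S^2=\sum_{N''\ge N}\b_{N''}^2$. Summing the last inequality gives $H(p_{N'})-H(p_N)\le CS^2$. By (3.1), $p_N=p_{N'}*\nu$ for a finitely supported probability $\nu$ on $[0,5\tau_N]$. By (3.3) and Pinsker's inequality $\|u-w\|_1^2\le2D(u|w)$, there is $h\in[0,5\tau_N]$ such that
$$\|p_{N'}-p_N(\cdot+h)\|_1\le CS.$$
By (3.2) and the Cauchy--Schwarz inequality, $\|p_N(\cdot+h)-p_N\|_1\le C\b_N$. Hence $\|p_{N'}-p_N\|_1\le CS$.

Thus $(p_N)$ is Cauchy in $L^1$. It converges weak$^*$ to $\s$, and the proposition follows.
\hfill\qed\enddemo

\heading \S4 Gentle sums of coboundaries\endheading

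Let $g$ be a real $1/q_k$-periodic function with a Lipschitz derivative, and let $v=\d_kg''$. Then $g\circ T^n=g(\cdot+n\d_k)$. The function $g'$ vanishes somewhere in each period, so
$$\|g\circ T-g\|_\infty\le|\d_k|\,\|g'\|_\infty\le\frac{\|v\|_1}{q_k}.\tag4.1$$
By Wirtinger's inequality and (0.1),
$$\|g'\|_2\le\frac{\|v\|_2}{2\pi q_k|\d_k|}\le q_{k+1}\|v\|_2.\tag4.2$$

\subheading{\it Definition}
A sequence $(g_k)_{k\ge1}$ of real functions is {\it gentle} if each $g_k$ is $1/q_k$-periodic with a Lipschitz derivative, and the functions $v_k=\d_kg_k''$ satisfy
$$\|v_k\|_\infty\le\frac12,\qquad\sum_k\|v_k\|_2^2<\infty.$$

Fix a gentle sequence and $c\in\R$. For $J\subset\N$ set
$$\v_J(x)=dx+c+\sum_{k\in J}\bigl(g_k(Tx)-g_k(x)\bigr).$$
By (4.1), the series converges uniformly in $x$ and $J$. The aim of this section is the following result.

\proclaim{Theorem 4.1}
The operator $V_{\v_\N}$ has Lebesgue spectrum of multiplicity $|d|$.
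\endproclaim

We verify the hypothesis of proposition 3.1. For an affine cocycle one can take $L$ to be translation by $h/d$. In general we use a translation of variable length, which compensates for the one term of the series that matters at times of order $N$.

\proclaim{Lemma 4.2}
There are numbers $\b_N$ with $\sum_N\b_N^2<\infty$ and the following property. For every $J\subset\N$, every $N$ and every $|h|\le1/(16N)$, there is a unitary operator $L$ on $L^2(\T)$ such that
$$\|e(-nh)LV_{\v_J}^n\psi-V_{\v_J}^n\psi\|_2\le C(\|\psi\|_\infty+\|\psi'\|_\infty)\Bigl(1+\frac{|n|}N\Bigr)^2\b_N$$
for all $n\in\Z$ and all trigonometric polynomials $\psi$.
\endproclaim
\demo{Proof}
{\it The numbers $\b_N$.} Given $N$, let $k$ satisfy $q_k\le N<q_{k+1}$. Set
$$M=\min\Bigl(N,\frac1{N|\d_k|}\Bigr),\qquad
\g_N^2=\sum_{m\ne0}|\widehat v_k(m)|^2\min\Bigl(\frac{|m|}M,\frac M{|m|}\Bigr)^2,$$
and
$$\b_N=\frac1N+\g_N+\sum_{l<k}\frac{q_{l+1}}N\|v_l\|_2+\sum_{l>k}\frac N{q_l}\|v_l\|_2.$$
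For fixed $k$, the values of $M$ lie in two geometric progressions of ratio $2$, and each is taken at most twice. Hence $\sum_N\g_N^2\le C\sum_k\|v_k\|_2^2$.

In the last two terms of $\b_N$, the coefficients of $\|v_l\|_2$ have bounded sum over $l$ for fixed $N$, by (0.2). They also have bounded sum over $N$ for fixed $l$, because $l<k$ forces $N\ge q_{l+1}$, and $l>k$ forces $N<q_l$. By Schur's test, $\sum_N\b_N^2<\infty$.

Replacing some of the $g_l$ by $0$ does not increase $\b_N$. So we may assume that $J=\N$, and write $\v=\v_\N$.

\smallskip
{\it The operator $L$.} Let $\rho(x)=\sqrt\pi Me^{-\pi^2M^2x^2}$. This is a probability density on $\R$ with Fourier transform $e^{-\xi^2/M^2}$. Put
$$G=g_k*\rho,\qquad w=v_k*\rho=\d_kG''.$$
Then $\|w\|_\infty\le\frac12$, and $\|w'\|_\infty\le\frac12\|\rho'\|_1\le2N$. For $x>0$, both $xe^{-x^2}$ and $(1-e^{-x^2})/x$ are at most $\min(x,1/x)$. So, by Parseval's identity,
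$$\frac{\|w'\|_2}M\le C\g_N,\qquad M|\d_k|\,\|(g_k-G)'\|_2\le C\g_N.\tag4.3$$

Define
$$\xi(x)=\frac h{d+w(x)},\qquad\Phi_s(x)=x+s\xi(x)\quad(0\le s\le1),\qquad\Phi=\Phi_1.$$
Since $|d+w|\ge\frac12$, we have $|\xi|\le1/(8N)$ and $|\xi'|\le|w'|/(4N)\le\frac12$. Thus each $\Phi_s$ is a diffeomorphism of $\T$, and $\|F\circ\Phi_s\|_2\le\sqrt2\|F\|_2$ for $F\in L^2$. For $F\in C^1(\T)$ it follows that
$$\|F\circ\Phi_s-F\|_2\le\min\Bigl(3\|F\|_2,\frac{\|F'\|_2}N\Bigr).\tag4.4$$
Let $L\psi=\sqrt{\Phi'}\cdot\psi\circ\Phi$. This is a unitary operator, and by (4.3)
$$\|\sqrt{\Phi'}-1\|_2\le\|\xi'\|_2\le C\g_N.\tag4.5$$

\smallskip
{\it The phase error.} Fix $n\in\Z$, and put $A=1+|n|/N$. For a function $g$, write $\Delta g=F\circ\Phi-F$, where $F=g\circ T^n-g$. We have
$$\v^{(n)}(x)=dnx+\text{const}+\sum_l\bigl(g_l(T^nx)-g_l(x)\bigr),$$
and $h=(d+w)\xi$. Therefore
$$E:=\v^{(n)}\circ\Phi-\v^{(n)}-nh=\sum_{l\ne k}\Delta g_l+\Delta(g_k-G)+(\Delta G-n\xi w).$$

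If $g$ is $1/q_l$-periodic, then $\|F\|_2\le|n\d_l|\,\|g'\|_2$ and $\|F'\|_2\le2\|g'\|_2$. So by (4.4),
$$\|\Delta g\|_2\le3\min\Bigl(\frac1N,|n\d_l|\Bigr)\|g'\|_2.\tag4.6$$
Together with (4.2), this gives
$$\|\Delta g_l\|_2\le3\frac{q_{l+1}}N\|v_l\|_2\quad(l<k),\qquad
\|\Delta g_l\|_2\le3A\frac N{q_l}\|v_l\|_2\quad(l>k).$$
Since $\min(1/N,|n\d_k|)\le AM|\d_k|$, (4.6) and (4.3) give $\|\Delta(g_k-G)\|_2\le CA\g_N$.

For the remaining term, Taylor's formula gives
$$\Delta G(x)=n\xi(x)\int_0^1\!\!\int_0^1w(\Phi_s(x)+tn\d_k)\,ds\,dt.$$
By (4.4), and since $1/M=\max(1/N,N|\d_k|)$,
$$\|w(\Phi_s(\cdot)+tn\d_k)-w\|_2\le\Bigl(\frac1N+|n\d_k|\Bigr)\|w'\|_2\le A\frac{\|w'\|_2}M.$$
As $|n\xi|\le A$, (4.3) gives $\|\Delta G-n\xi w\|_2\le CA^2\g_N$. Altogether,
$$\|E\|_2\le CA^2\b_N.\tag4.7$$

Finally,
$$e(-nh)LV_\v^n\psi-V_\v^n\psi=e(\v^{(n)})\bigl[\sqrt{\Phi'}\,e(E)\,\psi\circ T^n\circ\Phi-\psi\circ T^n\bigr].$$
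The lemma follows from (4.5), (4.7) and the bound $|\psi\circ T^n\circ\Phi-\psi\circ T^n|\le\|\psi'\|_\infty/N$.
\hfill\qed\enddemo

\demo{Proof of theorem 4.1}
Let $\psi$ be a trigonometric polynomial, and let $\s^J$ be its spectral measure under $V_{\v_J}$. By lemma 4.2 and proposition 3.1, $\s^J$ has a density $p^J$, and $\s^J*\k_N\to p^J$ in $L^1$, uniformly in $J$. In particular, by the uniformity lemma, each $V_{\v_J}$ has Lebesgue spectrum of constant multiplicity.

Give the subsets of $\N$ the product topology. The map $J\mapsto V_{\v_J}$ is norm continuous. So, for fixed $N$, the map $J\mapsto\s^J*\k_N$ is continuous into $L^1$. By uniform convergence, $J\mapsto p^J$ is continuous into $L^1$ as well.

For $R\ge|d|$, let $\Sigma_R^J(\theta)$ be the matrix of densities of the mixed spectral measures of the vectors $e_m\ (|m|\le R)$. By polarisation, $J\mapsto\Sigma_R^J$ is continuous into $L^1$. The multiplicity of $V_{\v_J}$ equals $\sup_R\text{rank}\,\Sigma_R^J(\theta)$ for a.e. $\theta$.

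If $J=\{1,\dots,K\}$, then $\v_J$ is cohomologous to $dx+c$, so $\Sigma_R^J$ has rank at most $|d|$ a.e. Letting $K\to\infty$ along a subsequence with a.e. convergence shows the same for $\Sigma_R^\N$. Thus $V_{\v_\N}$ has multiplicity at most $|d|$.

If $J=\{K,K+1,\dots\}$, then $\v_J$ is cohomologous to $\v_\N$, and $\Sigma_R^J\to\Sigma_R^\emptyset$ in $L^1$ as $K\to\infty$. The block of $\Sigma_R^\emptyset$ belonging to $e_0,\dots,e_{|d|-1}$ is the identity matrix. So for large $K$, $\Sigma_R^J$ has rank at least $|d|$ on a set of positive measure. Thus $V_{\v_\N}$ has multiplicity at least $|d|$.
\hfill\qed\enddemo

\heading \S5 Proof of theorem 2\endheading

In view of theorem 4.1, it remains to prove the following.

\proclaim{Proposition 5.1}
Let $f:\T\to\R$ be absolutely continuous, with $f'\in L\log L$. There is a gentle sequence $(\tilde g_k)$ such that $f$ is cohomologous to
$$\int f+\sum_k(\tilde g_k\circ T-\tilde g_k).$$
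\endproclaim

Put $u=f'$. We may assume that $u\ne0$. We first extract from $u$ the frequencies which resonate with $\a$.

Let $\chi$ be the even function equal to $1$ on $[0,1]$, to $2-x$ on $[1,2]$, and to $0$ on $[2,\infty)$. Set $M_k=q_{k+1}/20$. Let $\Pi_k$ be the Fourier multiplier with symbol
$$\chi_k(m)=\cases\chi(m/M_k)&\text{if }m\in q_k\Z\setminus\{0\},\\ 0&\text{otherwise.}\endcases$$
It is obtained by averaging over translations by multiples of $1/q_k$, convolving with a de la Vall\'ee Poussin kernel, and subtracting the mean. So its norm is at most $4$ on $L^1$ and on $L^\infty$, and at most $1$ on $L^2$. Its symbol is supported in $q_k\le|m|<q_{k+1}/10$.

Let $v_k=\Pi_ku$, and let $g_k$ be the trigonometric polynomial of zero mean with $\d_kg_k''=v_k$. It is real and $1/q_k$-periodic. By (4.1), the series $\sum_k(g_k\circ T-g_k)$ converges uniformly.

\proclaim{Lemma 5.2}
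The function $f_*=f-\int f-\sum_k(g_k\circ T-g_k)$ is a coboundary.
\endproclaim
\demo{Proof}
Since $|e(m\a)-1|\ge4\|m\a\|$, it is enough to show that
$$\sum_{m\ge1}\frac{|\widehat{f_*}(m)|^2}{\|m\a\|^2}<\infty.\tag5.1$$
For $q_k\le m<q_{k+1}$,
$$\widehat{f_*}(m)=\frac{\widehat u(m)}{2\pi im}\Bigl(1-\chi_k(m)\frac{e(m\d_k)-1}{2\pi im\d_k}\Bigr),$$
and the bracket has modulus at most $2$. We bound $|\widehat{f_*}(m)|/\|m\a\|$ by $w(m)|\widehat u(m)|$, distinguishing three cases.

(a) Suppose $m\le M_k$ and $q_k\mid m$. Then $\|m\a\|=|m\d_k|$, and the bracket has modulus at most $\pi|m\d_k|$. We take $w(m)=1/m$.

(b) Suppose $m\le M_k$ and $q_k\nmid m$. Then $|m\d_k|\le1/(20q_k)$, so $\|m\a\|\ge\frac12\|mp_k/q_k\|$. We take $w(m)=1/(m\|mp_k/q_k\|)$. For each $j\ge1$, the sum of $w(m)^2$ over such $m$ in $[jq_k,(j+1)q_k)$ is at most $C/j^2$.

(c) Suppose $m>M_k$. We take $w(m)=20/(q_{k+1}\|m\a\|)$. By (0.1), the points $m\a\ (0\le m<q_{k+1})$ are $1/(2q_{k+1})$-separated in $\T$. So the sum of $w(m)^2$ over such $m$ is at most $C$.

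Thus $\sum_{q_k\le m<q_{k+1}}w(m)^2\le C$ for every $k$. Let $m_k$ maximise $|\widehat u|$ on $[q_k,q_{k+1})$. Then the sum in (5.1) is at most $C\sum_k|\widehat u(m_k)|^2$.

Since $m_{k+3}\ge2m_k$, the sequence $(m_k)$ is a union of three lacunary sequences. By Zygmund's theorem (\cite{Zy, chapter XII, \S7}), the Fourier coefficients of a function in $L(\log L)^{1/2}$ are square summable along any lacunary sequence. This proves (5.1).
\hfill\qed\enddemo

\proclaim{Lemma 5.3}
The numbers $\e_k=\int\min(v_k^2,|v_k|)$ satisfy $\sum_k\e_k<\infty$.
\endproclaim
\demo{Proof}
Let $\phi_k=\max(-1,\min(1,v_k))$ and $\psi_k=\Pi_k\phi_k$. Then $\psi_k$ is real, $1/q_k$-periodic and of zero mean, and
$$\|\psi_k\|_\infty\le4,\qquad\|\psi_k\|_2^2\le\e_k,\qquad\int u\psi_k=\int v_k\phi_k=\e_k.$$
Fix $K$, and put $\Psi=\sum_{k\le K}\psi_k$ and $S=\sum_{k\le K}\e_k$.

Let $|\l|\le\frac14$. Then $e^{\l\psi_k}\le P_k:=1+\l\psi_k+\l^2\psi_k^2$. By (0.2), the trigonometric polynomial $\prod_{l<k}P_l$ has degree at most $\sum_{l<k}q_{l+1}/5<q_k$. Since $P_k$ is $1/q_k$-periodic, it follows that $\int\prod_{l\le k}P_l=\int\prod_{l<k}P_l\cdot\int P_k$. Hence
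$$\int e^{\l\Psi}\le\prod_{k\le K}(1+\l^2\e_k)\le e^{\l^2S}.$$

Let $w=|u|/\|u\|_1$. Then $\int w\log w<\infty$. By Jensen's inequality, $\int wF\le\int w\log w+\log\int e^F$ for bounded real $F$. Taking $F=\l|\Psi|$ with $0<\l\le\frac14$ gives
$$S=\int u\Psi\le\frac{\|u\|_1}\l\Bigl(\int w\log w+\log2+\l^2S\Bigr).$$
Choose $\l$ with $\l\|u\|_1\le\frac12$. Then $S$ is bounded independently of $K$.
\hfill\qed\enddemo

\demo{Proof of proposition 5.1}
We alter each $g_k$ on a set of measure $O(\e_k)$, by a Calder\'on--Zygmund decomposition.

By lemma 5.3, $\|v_k\|_1\le\sqrt{\e_k}+\e_k\le\frac1{16}$ for all large $k$. For the finitely many other $k$, put $\tilde g_k=0$.

For large $k$, bisect $[0,1/q_k)$ repeatedly, and select the maximal intervals $I$ on which the mean of $|v_k|$ exceeds $\frac1{16}$. On each of them this mean is at most $\frac18$. Let $O_k\subset\T$ be the union of these intervals and their translates by multiples of $1/q_k$. Off $O_k$, we have $|v_k|\le\frac1{16}$ a.e. On each selected interval,
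$$\frac{|I|}{32}\le\int_{I\cap[|v_k|>1/32]}|v_k|,$$
whence $|O_k|\le C\e_k$.

Let $\tilde v_k=v_k$ off $O_k$. On each selected interval $I$, and on its translates, let $\tilde v_k$ be the orthogonal projection of $v_k$ onto the affine functions on that interval. The kernel of this projection is bounded by $4/|I|$. Hence
$$\|\tilde v_k\|_\infty\le\frac12,\qquad\|\tilde v_k\|_2^2\le\e_k+|O_k|\le C\e_k.$$
On each $I$, the function $\tilde v_k-v_k$ is orthogonal to $1$ and to $x$. Therefore
$$\tilde g_k(x)=g_k(x)+\frac1{\d_k}\int_0^x(x-y)(\tilde v_k-v_k)(y)\,dy$$
defines a $1/q_k$-periodic function, which agrees with $g_k$ off $O_k$ and satisfies $\d_k\tilde g_k''=\tilde v_k$. So $(\tilde g_k)$ is gentle.

By the Borel--Cantelli lemma, the series $\Gamma=\sum_k(g_k-\tilde g_k)$ has only finitely many non-zero terms at a.e. point. Consequently
$$\sum_k(g_k\circ T-g_k)-\sum_k(\tilde g_k\circ T-\tilde g_k)=\Gamma\circ T-\Gamma\quad\text{a.e.}$$
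Together with lemma 5.2, this proves the proposition.
\hfill\qed\enddemo

\demo{Proof of theorem 2}
By proposition 5.1, $\v$ is cohomologous to the cocycle $\v_\N$ of some gentle sequence, with $c=\int f$. By theorem 4.1, $V_\v$ has Lebesgue spectrum of multiplicity $|d|$. The same applies to $l\v$ for every $l\ne0$, which gives the statement about $T_\v$.
\hfill\qed\enddemo

\heading References\endheading

\noindent[A-L-V] J. Aaronson, M. Lema\'nczyk, D. Voln\'y, {\it A salad of cocycles}, arXiv:math/0408166. Abridged version: {\it A cut salad of cocycles}, Fund. Math. 157 (1998), 99--119.

\noindent[An] H. Anzai, {\it Ergodic skew product transformations on the torus}, Osaka Math. J. 3 (1951), 83--99.

\noindent[A-B-J] J. Asch, O. Bourget, A. Joye, {\it On stable quantum currents}, J. Math. Phys. 61 (2020).

\noindent[Da] A. I. Danilenko, {\it A survey on spectral multiplicities of ergodic actions}, Ergodic Theory Dynam. Systems 33 (2013); arXiv:1104.1961.

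\noindent[D-K] P. Deift, R. Killip, {\it On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999), 341--347.

\noindent[Gu] M. Guenais, {\it Une majoration de la multiplicit\'e spectrale d'op\'erateurs associ\'es \`a des cocycles r\'eguliers}, Israel J. Math. 105 (1998).

\noindent[He] H. Helson, {\it Cocycles on the circle}, J. Operator Theory 16 (1986), 189--199.

\noindent[Iw] A. Iwanik, {\it Anzai skew products with Lebesgue component of infinite multiplicity}, Bull. London Math. Soc. 29 (1997), 195--199.

\noindent[I-L-M] A. Iwanik, M. Lema\'nczyk, C. Mauduit, {\it Piecewise absolutely continuous cocycles over irrational rotations}, J. London Math. Soc. 59 (1999), 171--187.

\noindent[I-L-R] A. Iwanik, M. Lema\'nczyk, D. Rudolph, {\it Absolutely continuous cocycles over irrational rotations}, Israel J. Math. 83 (1993), 73--95.

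\noindent[K-L-S] Yu. M. Kabanov, R. Sh. Liptser, A. N. Shiryaev, {\it On the question of absolute continuity and singularity of probability measures}, Mat. Sb. 104 (1977).

\noindent[K-L] A. Kanigowski, M. Lema\'nczyk, {\it Spectral theory of dynamical systems}, arXiv:2006.11616.

\noindent[Ku] A. G. Kushnirenko, {\it Spectral properties of some dynamical systems with polynomial divergence of orbits}, Moscow Univ. Math. Bull. 29 (1974).

\noindent[L-V] P. Liardet, D. Voln\'y, {\it Sums of continuous and differentiable functions in dynamical systems}, Israel J. Math. 98 (1997), 29--60.

\noindent[Ti] R. Tiedra de Aldecoa, {\it Commutator methods for the spectral analysis of uniquely ergodic dynamical systems}, Ergodic Theory Dynam. Systems 35 (2015), 944--967.

\noindent[Zy] A. Zygmund, {\it Trigonometric series}, 2nd edition, Cambridge University Press, 1959.

\enddocument
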